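\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dist}{dist}

\title{Absolutely continuous spectrum for billiards in rational polygons}
\author{Claude}
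\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
No directional flow on a translation surface is mixing, but Boshernitzan conjectured that mixing appears once the direction is averaged. We prove a stronger statement for every surface whose periods satisfy a Diophantine condition: apart from the functions of the direction, the geodesic flow has purely absolutely continuous spectrum, and correlations decay at a polynomial rate. The result applies to the billiard in every rational triangle, in every rational polygon with algebraic side lengths, and in almost every polygon with prescribed rational angles.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a translation surface of area one, that is, a closed surface made by gluing the sides of Euclidean polygons by translations, and let $\phi^\theta_t$ be the unit speed flow on $M$ in the direction $\theta$. One would like to know how the orbits of these flows are distributed. The first return maps are interval exchange transformations, whose codings have linear complexity, and much follows from this alone. A minimal direction carries finitely many ergodic measures (Katok~\cite{K1}, Veech~\cite{V1}, Boshernitzan~\cite{Bos}), and Cyr and Kra~\cite{CK} proved the same for generic measures. By the theorem of Kerckhoff, Masur, and Smillie~\cite{KMS}, almost every direction carries just one. These are all statements about time averages. For a fixed direction the time average cannot be removed, since Katok~\cite{K2} showed that $\phi^\theta$ is never mixing.

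Boshernitzan conjectured that it can be removed if one averages over the direction instead (see~\cite{CH,Th}). Let $\Phi_t(z,\theta)=(\phi_t^\theta z,\theta)$ be the geodesic flow on $M\times S^1$, with the product probability measure. The conjecture asserts that for $F_1,F_2\in L^2(M\times S^1)$,
\begin{equation}\label{eq:conj}
\lim_{t\to\infty}\langle F_1\circ\Phi_t,F_2\rangle=\int\Big(\int_M F_1\,dz\Big)\overline{\Big(\int_M F_2\,dz\Big)}\,d\theta .
\end{equation}
Thomine~\cite{Th} calls this property Keplerian shear. Chaika and Hubert~\cite{CH} obtained convergence along a set of times of density one, for almost every surface in each $\mathrm{SL}_2(\R)$-orbit. Convergence along such a set is closely tied to weak mixing of $\phi^\theta$. Avila and Forni~\cite{AF} proved weak mixing for typical surfaces of genus at least two, and Arana-Herrera, Chaika, and Forni~\cite{ACF} determined the surfaces on which it holds in almost every direction. We prove~\eqref{eq:conj} for a large and explicit class of surfaces, and we do so by showing that the spectrum is absolutely continuous.

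Let $dx,dy$ be the coordinate forms of $M$. Write $\hol\gamma=(x(\gamma),y(\gamma))$ for their periods on $\gamma\in H_1(M;\Z)$, and $\TT\subset H^1(M;\R)$ for the \emph{tautological plane} that they span. We say that $M$ is \emph{Diophantine} if there are $c>0$ and $A\geq1$ such that
\begin{equation}\label{eq:dio}
|\hol\gamma|\geq c\|\gamma\|^{-A}\qquad\text{and}\qquad \dist(n,\TT)\geq c\|n\|^{-A}
\end{equation}
for all $\gamma\in H_1(M;\Z)$ with $\hol\gamma\neq0$ and all $n\in H^1(M;\Z)\setminus\TT$. Exact relations among the periods are allowed. Every surface whose periods are algebraic up to a common factor is Diophantine. We show:

\begin{theorem}\label{th:ac}
If $M$ is Diophantine, then its geodesic flow has purely absolutely continuous spectrum on the orthogonal complement of the functions of $\theta$.
\end{theorem}

This gives~\eqref{eq:conj} by the Riemann--Lebesgue Lemma. The proof also gives a rate.

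\begin{theorem}\label{th:rate}
If $M$ is Diophantine, then there are $c,C>0$ such that for all Lipschitz $f_1,f_2\colon M\to\R$ and all $t\geq1$,
$$
\Big|\iint f_1(\phi^\theta_tz)f_2(z)\,dz\,d\theta-\int f_1\int f_2\Big|\leq Ct^{-c}\|f_1\|_{\rm Lip}\|f_2\|_{\rm Lip}.
$$
\end{theorem}

The surfaces that come from billiards form a null set, so it matters that these theorems apply to individual surfaces. As an application, we obtain:

\begin{theorem}\label{th:billiard}
Let $P$ be a polygon whose angles are rational multiples of $\pi$ and whose side lengths have algebraic ratios. Then the billiard flow on $P\times S^1$ has purely absolutely continuous spectrum on the orthogonal complement of its invariant functions, and correlations of Lipschitz functions on $P$ decay polynomially. The same holds for almost every polygon with any prescribed rational angles.
\end{theorem}

In particular, this covers all rational triangles and all regular polygons. Our proof uses both inequalities in~\eqref{eq:dio}, and we do not know if they can be dropped. We also do not determine the spectral multiplicity, nor whether the spectral type is equivalent to Lebesgue measure. The method does not reach irrational polygons, where weak mixing of triangles was recently announced in~\cite{OA}.

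\section{Background and notation}

We write $e(t)=e^{2\pi it}$, and $a\lesssim b$ if $a\leq Cb$. The genus of $M$ is $g$, and $\Sigma$ is its set of singular points (on a torus we mark one point).

For $s\in[0,1)$, let $\phi^s$ be the flow of $s\partial_x+\partial_y$. For an integer $j\geq0$, called a \emph{level}, let $M_{j,s}$ be the surface $M$ with the coordinate forms
$$
dX=2^j(dx-s\,dy),\qquad dY=2^{-j}dy .
$$
Thus $M_{j,s}=g_{j\log2}u_{-s}M$, where $g_t$ and $u_s$ are the Teichm\"uller and horocycle flows. A \emph{window} of level $j$ is an interval $[m4^{-j},(m+1)4^{-j})\subset[0,1)$, and $I_j(s)$ is the one containing $s$. If a window $I$ of level $j$ has left endpoint $s$, we set $M_I=M_{j,s}$. The Hodge norms of these surfaces, on cohomology, homology, and exterior powers, are denoted $\|\cdot\|_{j,s}$ and $\|\cdot\|_I$. Lengths, and Hodge norms on $H^1$, change by a factor of at most $2$ when $j$ changes by one or when $s$ moves in a window of level $j$.

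Any $n\in H^1(M;\R)$ can be written as $n=\lambda_n\,dy+\xi\,dX+\ell(n)$, where $\ell(n)$ lies in the symplectic complement $\TT^\perp$ and does not depend on $(j,s)$. Then
\begin{equation}\label{eq:split}
\|n-\lambda\,dy\|_{j,s}^2=4^j(\lambda_n-\lambda)^2+\xi^2+\|\ell(n)\|_{j,s}^2 .
\end{equation}

By Eskin, Mirzakhani, and Mohammadi~\cite{EM,EMM}, the $\mathrm{SL}_2(\R)$-orbit closure $\CN$ of $M$ is an affine invariant submanifold, carrying an ergodic probability measure $\mu$. We delete from $\CN$ its self-intersection locus, which is null and misses the orbit of $M$. We use the following facts about the Kontsevich--Zorich cocycle over $\CN$.

\begin{theorem}\label{th:cited}
There are a totally real number field $\kk$ and a flat subbundle $V\subset H^1$, defined over $\Q$, with the following properties.
\begin{enumerate}[(i)]
\item {\rm(Wright~\cite{W}, Filip~\cite{Fil1}.)} The field $\kk$ acts on $V_\Q$. Its eigenbundles $V_\iota$, indexed by the embeddings of $\kk$, are mutually orthogonal flat Hodge substructures, and $V_{\rm id}\supset\TT$ is the image of the tangent bundle of $\CN$.
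\item {\rm(Eskin, Filip, and Wright~\cite[Theorem 1.2]{EFW}, Filip~\cite{Fil2}.)} On each $V^0_\iota=V_\iota\cap\TT^\perp$, the algebraic hull is the full symplectic group and no Lyapunov exponent vanishes.
\item {\rm(\cite[Appendix C]{EM}, Chaika and Eskin~\cite[Sections 2.2 and 4]{CE}.)} In a strongly irreducible invariant subbundle of an exterior power of $H^1$, over $\mu$-almost every surface, each nonzero vector grows at the top Lyapunov rate in almost every direction.
\end{enumerate}
\end{theorem}

Along the orbit of $M$ we regard $V$ as a fixed subspace of $H^1(M;\R)$. Set $V^0=V\cap\TT^\perp$ and $V_\Z=V\cap H^1(M;\Z)$. Let $\Gamma$ be the lattice dual to $V_\Z$. It is a quotient of $H_1(M;\Z)$ on which $\hol$ is defined, and the symplectic form identifies $\Gamma\otimes\R$ isometrically with $V$.

The first lemma says that a fixed vector is unlikely to contract. It is a variant of the variational formulas of Forni~\cite{For}.

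\begin{lemma}\label{lem:contract}
There is $\alpha>0$ such that for every nonzero $w\in\bigwedge^mH^1(M;\R)$, every window $I$, and every $l$, the windows $I'\subset I$ lying $l$ levels below $I$ with $\|w\|_{I'}\leq\delta\|w\|_I$ cover a proportion $O(\delta^\alpha)$ of $I$.
\end{lemma}

\begin{proof}
The Hodge structures form a variation over the upper half plane, in which $M_{j,s}$ is the point $-s+i4^{-j}$. Let $\Theta$ be its Higgs field, which lowers the Hodge degree by one, and let $h=\|w\|^2$. Since $w$ is flat,
$$
\partial h=-2\langle\Theta w,w\rangle,\qquad\partial\bar\partial h=2\|\Theta w\|^2+2\|\Theta^*w\|^2 .
$$
Let $w_p$ be the Hodge components of $w$, and put $b_p=|\langle\Theta w_p,w_{p-1}\rangle|$ and $a_p=\|w_p\|\|w_{p-1}\|$. Then $\partial\bar\partial h\geq4\sum b_p^2/a_p$ and $\sum a_p\leq h\cos\frac{\pi}{m+2}$. By Cauchy--Schwarz, $|\partial h|^2\leq\cos\frac{\pi}{m+2}\cdot h\,\partial\bar\partial h$. Hence $\|w\|^{-\alpha}$ is superharmonic for small $\alpha$. Being positive, it dominates its Poisson integrals over horizontal lines. So the average of $\|w\|_{I'}^{-\alpha}$ is $O(\|w\|_I^{-\alpha})$.
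\end{proof}

Throughout, $N$ is a large integer. A property holds for \emph{typical} $s$ if, for some $c>0$ and all large $N$, it fails on a set of measure at most $2^{-cN}$.

For compact $K\subset\CN$, a window $I$ of level $j$ is \emph{$K$-thick} if $M_{j,s}\in K$ for all $s\in I$. We always take $K$ large enough that $[0,1)$ is thick. A nonzero vector is \emph{admissible} if it lies in $V$, or if it is a decomposable element of $\bigwedge^mV_\iota^0$ with $0<m<\dim V_\iota^0$. A window $I$ is \emph{$(p,S)$-expanding} if for each admissible $w$ we have $\|w\|_{I'}\geq2^{\vartheta S}\|w\|_I$ for all but a proportion $p$ of the windows $I'\subset I$ lying $S$ levels below $I$. Here $\vartheta$ is the constant of the next proposition. When $s$ is understood, we apply these words to a level $j$, meaning $I_j(s)$. The proposition is a large deviation estimate of the kind proved in~\cite{AAEKMU}.

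\begin{proposition}\label{prop:typical}
There is $\vartheta\in(0,1)$ with the following property. For each $\eps>0$ there is a compact $K$ such that, for all $p>0$ and all large $S$, a typical $s$ has at most $\eps N$ levels $j\leq2N$ which are not both $K$-thick and $(p,S)$-expanding.
\end{proposition}

\begin{proof}
The bundles $\TT$, $V_\iota^0$, and the nontrivial irreducible summands of $\bigwedge^mV^0_\iota$ are strongly irreducible with positive top exponent, by Theorem~\ref{th:cited}(ii). Let $3\vartheta$ be the least of these exponents. A decomposable vector of intermediate degree is not fixed by the symplectic group. So each admissible $w$ has a component of size $\gtrsim\|w\|$ in one of these bundles. For almost every $M'\in\CN$ and almost every $r$, the vectors of such a bundle which grow below the top rate along $g_tu_rM'$ form a proper subspace. By (iii) and compactness, a vector makes a small angle with this subspace only for a set of $r\in[-1,1]$ of small measure, uniformly in the vector. Therefore the open set of $M'$ such that
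$$
\big|\{r\in[-1,1]\colon\|w\|_{g_{S\log2}u_rM'}\leq4^{\vartheta S}\|w\|_{M'}\}\big|<p/8\quad\text{for all admissible }w
$$
has measure tending to $1$ with $S$. Let $G$ be its intersection with a fixed relatively compact open set of nearly full measure. If $g_tu_{-s}M\in G$ for some $t\in[(j-1)\log2,j\log2]$, then $I_j(s)$ is expanding, and it is thick for a suitable $K$.

It remains to show that if $\mu(G)>1-\eps$, then for typical $s$ the ray $g_tu_{-s}M$ spends a proportion $O(\eps)$ of its first $2N$ levels outside $G$. By~\cite[Theorem 2.11]{EMM}, there are finitely many proper invariant submanifolds with this property: if a compact set $F$ misses them and $l$ is large, then starting from any $M_I\in F$ the expected proportion of the next $l$ levels spent outside $G$ is at most $2\eps$. By~\cite[Proposition 2.13]{EMM}, there is a function $h\geq1$, finite at $M$ and distorted boundedly by bounded elements of $\mathrm{SL}_2(\R)$, whose sublevel sets have compact closures missing these submanifolds, and such that $\E(h(M_{I'})\mid I)\leq h(M_I)/4+b$ over some fixed number of levels. In one such step the expectation of $h+b'$ is multiplied by at most $1+b/b'$, and by at most half of this when $h\geq2b'$. For large $b'$, Markov's inequality shows that a typical $s$ spends all but a proportion $\eps$ of its levels in a fixed sublevel set $F$. Azuma's inequality completes the proof.
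\end{proof}

\begin{lemma}\label{lem:drift}
Suppose numbers $D_I>0$ are attached to the windows, and change by a factor of at most $C_0$ from one level to the next. Let $\CG$ be a family of windows such that for each $I\in\CG$, the windows $I'\in\CG$ lying $S$ levels below $I$ with $D_{I'}<2^{\vartheta S/2}D_I$ cover at most a proportion $p$ of $I$. If $p$ is small in terms of $C_0$ and $\vartheta$, then for every window $J$ of level $j$ and all but a proportion $O(2^{-cl})$ of the $s\in J$,
$$
D_{I_{j+l}(s)}\geq2^{\vartheta l/4}(2C_0)^{-2t-2S}D_J ,
$$
where $t$ is the number of $i\in[j,j+l]$ with $I_i(s)\notin\CG$.
\end{lemma}

\begin{proof}
Each residue class modulo $S$ cuts $[j,j+l]$ into steps of length $S$. By Azuma's inequality, outside a proportion $O(2^{-cl})$ every class has at most $2pl/S$ steps which join two windows of $\CG$ and do not expand. Use a class containing at most $t/S$ levels outside $\CG$.
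\end{proof}

\section{Main results}

Let $\CE\subset L^2(M)$ be the closed span of the functions $z\mapsto e(\int^z n)$, where $n\in\TT$ is a constant form with integer periods. These are eigenfunctions of every $\phi^\theta$. The space $\CE$ consists of the functions pulled back from a torus of dimension at most two. The projection onto it is a conditional expectation which commutes with every $\phi^\theta$, and so it is bounded on Lipschitz functions.

For $f\in L^2(M)$ define $\sigma_\theta$ by $\langle f\circ\phi_t^\theta,f\rangle=\int e(\lambda t)\,d\sigma_\theta(\lambda)$, and define $\sigma_s$ in the same way from $\phi^s$. Write $\psi_R(\lambda)=R\psi(R\lambda)$. We deduce Theorems~\ref{th:ac} and~\ref{th:rate} from a single estimate:

\begin{theorem}\label{th:main}
Let $M$ be Diophantine. There is $c>0$ with the following property. Let $b$ be a Lipschitz function on $S^1$, and let $\psi$ be a Schwartz function with $\hat\psi$ supported in $\{1/2\leq|t|\leq2\}$. Then, uniformly over $f\perp\CE$ with $\|f\|_{\rm Lip}\leq1$,
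$$
\Big\|\int b(\theta)\,\sigma_\theta*\psi_{2^N}\,d\theta\Big\|_{L^1(\R)}\lesssim2^{-cN}.
$$
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{th:ac} and~\ref{th:rate}]
The spectral measure of $f(z)b(\theta)$ for $\Phi$ is $\int|b|^2\sigma_\theta\,d\theta$. Suppose $f\perp\CE$, and $f$ and $b$ are Lipschitz. By Theorem~\ref{th:main}, the Littlewood--Paley series of this measure converges in $L^1$. So the measure is absolutely continuous, and its Fourier transform is $O(t^{-c})$. If instead $f=e(\int n)$ with $n=n_1dx+n_2dy\neq0$, then the measure is the image of $|b|^2d\theta$ under $\theta\mapsto n_1\cos\theta+n_2\sin\theta$. This is absolutely continuous, and for $b=1$ its Fourier transform is $O(t^{-1/2})$, uniformly in $n$. Products of these two kinds span a dense subspace of the complement of the functions of $\theta$, which proves Theorem~\ref{th:ac}. Theorem~\ref{th:rate} follows by splitting $f_1$ and $f_2$ along $\CE$ and polarizing.
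\end{proof}

We outline the proof of Theorem~\ref{th:main}. Fix a window $J$ of level $j$ slightly less than $N$. For $s\in J$, the shape of $\sigma_s$ near a frequency $\lambda$ is determined by the character $\lambda\,dy\in V/V_\Z$ and a bounded number of coefficients. Adding $\xi\,dX$ to the character shears this family of measures: it translates $\sigma_s$ by an amount proportional to $\xi s$. We show that the characters spread out in the direction of $V^0$ (Section~\ref{sec:fourier}), and that $\sigma_s$ splits its mass at most scales (Section~\ref{sec:res}). Together these force each shape to occur with a whole Cantor set of shears. For some shear in any such Cantor set, the average over $s$ is smooth at scale $2^{-N}$ (Section~\ref{sec:shear}). Thus the frequencies at which the average is not smooth have small mass (Section~\ref{sec:proof}).

\section{The unfolding of a rational polygon}

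The billiard flow in a rational polygon $P$ is a factor of the geodesic flow on its unfolding $M$~\cite{ZK}, and Lipschitz functions on $P$ lift to Lipschitz functions on $M$. Condition~\eqref{eq:dio} is unchanged by rotating and rescaling. So Theorem~\ref{th:billiard} follows from:

\begin{proposition}
The unfolding of a rational polygon with algebraic side lengths is Diophantine. So is the unfolding of almost every polygon with given rational angles.
\end{proposition}

\begin{proof}
Make one side horizontal. The polygons with given angles are parametrized by an open set of free side lengths, and the coordinates of the periods are linear forms in these lengths with real algebraic coefficients. Consider $|\hol\gamma|^2$, and the sum of the squares of the $3\times3$ minors of $(n,dx,dy)$, which is comparable to $\dist(n,\TT)^2$. Both are polynomials of bounded degree in the lengths. Their coefficients lie in a fixed number field and have height polynomial in $\|\gamma\|$ or $\|n\|$. For algebraic lengths, \eqref{eq:dio} is Liouville's inequality. In general, Liouville's inequality shows that each such polynomial is zero or has a coefficient which is at least polynomially small. On a compact set of lengths it is then less than $\|\gamma\|^{-2A}$, or $\|n\|^{-2A}$, only on a set whose measure is summable when $A$ is large. Apply the Borel--Cantelli Lemma.
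\end{proof}

\section{The local mass of a spectral measure}\label{sec:local}

From now on $M$ is Diophantine and $f$ is as in Theorem~\ref{th:main}. Define
$$
P_j(\lambda)=P_j^s(\lambda)=4^{-j}+\int\frac{d\sigma_s(\lambda')}{1+4^j(\lambda'-\lambda)^2}.
$$
Let $\CD_j$ be the partition of $\R$ into dyadic intervals of length $2^{-j}$. For $\Lambda\in\CD_j$, let $P_j(\Lambda)$ be the supremum of $P_j$ on $\Lambda$. Directly from the definition, $P_j$ decreases with $j$, we have $\sigma_s(\Lambda)\leq2P_j(\Lambda)$, and
\begin{equation}\label{eq:P}
P_j(\lambda')\leq2\big(1+4^j(\lambda-\lambda')^2\big)P_j(\lambda),\qquad
\sum_{\Lambda'\in\CD_{j+l},\,\Lambda'\subset\Lambda}P_{j+l}(\Lambda')\lesssim P_j(\Lambda).
\end{equation}
A level $j\geq L$ is \emph{$L$-flat} for $(s,\lambda)$ if $P_{j+L}(\lambda)\geq(1-1/L)P_{j-L}(\lambda)$. There is $\beta(L)>0$ such that
\begin{equation}\label{eq:decay}
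P_b(\lambda)\lesssim2^{-\beta(L)(b-a)}P_a(\lambda)
\end{equation}
whenever at least half of the levels in $[a,b]$ are not $L$-flat.

In this section $j$ is $K$-thick for $s$, and constants depend on $K$. We work in the coordinates of $M_{j,s}$, where $|\partial_Xf|\leq2^{-j}$, and we write $\omega=2^j\lambda$, so that $\omega\,dY=\lambda\,dy$. The endpoint of the straight segment from $z$ with displacement $v$ is denoted $z+v$. Put $U_tu(z)=u(z+(0,t))$ and $H_tu(z)=u(z+(t,0))$. Fix $\rho>0$ much smaller than every saddle connection of the surfaces in $K$.

\begin{lemma}\label{lem:compare}
For $v=(v_1,v_2)$ of bounded length, the function
$$
I_v(z)=v_2\int_0^1f(z+tv)e(-\omega tv_2)\,dt
$$
satisfies $\|I_v\|_2^2\lesssim P_j^s(\lambda)$. Consequently $P_j^{s'}\asymp P_j^s$ for $s'\in I_j(s)$.
\end{lemma}

\begin{proof}
For vertical $v$ this is the spectral theorem. By concatenation we may assume $|v|\leq\rho$. Slide the segment horizontally onto the vertical segment based at $z\pm(2\rho,0)$. For at least one sign no singular point is met, and then $I_v(z)=I_{(0,v_2)}(z\pm(2\rho,0))+O(2^{-j})$. This proves the bound. For the last statement, note that $P_j^{s'}(\lambda)-4^{-j}\asymp\int_0^1\|I_{(rt,t)}\|_2^2\,dt$ with $r=4^j(s'-s)$.
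\end{proof}

A level $j$ is \emph{$\eta$-resonant} for $(s,\lambda)$ if $\|n-\lambda\,dy\|_{j,s}\leq\eta$ for some $n\in V_\Z$. A \emph{wave} is a Lipschitz function $w\colon M\to S^1$, and $Dw=dw/(2\pi iw)$. We write $|\cdot|_{j,s}$ for the supremum norm of forms on $M_{j,s}$. The next lemma is a finite form of Veech's criterion~\cite{V2}.

\begin{lemma}\label{lem:veech}
There is $\eta_0=\eta_0(K)>0$ such that, for each $\eta>0$ and all large $L$, a thick $L$-flat level $j$ is $\eta$-resonant and satisfies $|\langle f,w\rangle|^2\geq P_j(\lambda)/4$ for every wave with $|Dw-\lambda\,dy|_{j,s}\leq\eta_0$.
\end{lemma}

\begin{proof}
Write $P=P_j(\lambda)$ and $\zeta=2^j(\lambda'-\lambda)$, and let $o(1)$ refer to $L\to\infty$. Flatness gives $4^{-j}=o(P)$ and
$$
\int_{|\zeta|\geq2^{1-L}}(1+4^{-L}\zeta^2)^{-1}\,d\sigma_s(\lambda')=o(P).
$$
So $u=P^{-1/2}2^L\int_0^{2^{-L}}e(-\omega t)U_tf\,dt$ has $\|u\|_2=1+o(1)$ and $\|U_tu-e(\omega t)u\|_2=o(1)$ for $|t|\leq1$. In particular, if each unit vertical segment meets a set $Z$ in length at most $\delta$, then $\int_Z|u|^2\leq2\delta+o(1)$. For $|t|\leq1$ we have $H_tu(z)=u(z)+o(1)$, unless $z$ and $z+(t,0)$ both lie within vertical distance $2^{-L}$ of the unit horizontal segments leaving $\Sigma$. Hence $\|H_tu-u\|_2=o(1)$.

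For $z$ at distance at least $\rho$ from $\Sigma$, let $\tilde u(z)$ be the average of $u(z+v)e(-\omega v_2)$ over $v\in[0,\rho/10]^2$. On the set of such $z$ we have $\|u-\tilde u\|_2=o(1)$. Passing along a chain of overlapping squares gives
$$
\tilde u(z')=e\Big(\omega\int_\gamma dY\Big)\tilde u(z)+o(1)
$$
for every path $\gamma$ of bounded length from $z$ to $z'$. The $\rho$-neighborhood of $\Sigma$ carries only $O(\rho)+o(1)$ of $\int|u|^2$, so $|\tilde u|=1+O(\rho)+o(1)$. Letting $\gamma$ run over a basis of homology, we find an integer class $n$ with $\|n-\omega\,dY\|=o(1)$. The projection of $n$ to $V^\perp$ is small and lies in a lattice, so $n\in V_\Z$.

The same relation shows that $\tilde u\bar w$ is constant up to $O(\eta_0)+o(1)$. So $|\langle u,w\rangle|\geq3/4$ if $\rho$ and $\eta_0$ are small. Finally, $f-P^{1/2}u$ is obtained from $f$ by a spectral multiplier of size $O(\min(1,|\zeta|))$, and $\|(\partial_Y-2\pi i\omega)w\|_2\lesssim\eta_0$. By Cauchy--Schwarz, $|\langle f-P^{1/2}u,w\rangle|\lesssim\eta_0P^{1/2}$.
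\end{proof}

\begin{lemma}\label{lem:wave}
If $w$ is a wave with $|Dw-\lambda\,dy-\xi\,dX|_{j,s}\leq\eta$ and $|\xi|\geq1/\rho$, then $|\langle f,w\rangle|\lesssim(\eta+|\xi|^{-1})P_j(\lambda)^{1/2}$.
\end{lemma}

\begin{proof}
Let $P=P_j(\lambda)$ and $u=\rho^{-1}\int_0^\rho e(-\omega t)U_tf\,dt$. Then $\|u\|_2^2\lesssim P$ and, as above, $|\langle f-u,w\rangle|\lesssim\eta P^{1/2}$. Along a horizontal line, $u$ is $2^{-j}$-Lipschitz except for jumps which are at least $\rho$ apart. Hence $\|H_tu-u\|_1\lesssim|t|P^{1/2}$ for $|t|\leq\rho$. For $t=1/(2\xi)$ we have $H_tw=-w+O(\eta)$, and so $|\langle u,w\rangle|\lesssim(\eta+|t|)P^{1/2}$.
\end{proof}

We now express long orbit integrals through characters. Triangulate $M_{j,s}$ by saddle connections, with triangles of bounded shape and size. Join a base point to each triangle by a path of bounded length. An oriented crossing $E$ of an edge, from a triangle $\Delta$ to a triangle $\Delta'$, then determines a class $\gamma_E\in\Gamma$. Let $|r|\leq1$ and $T\geq1$. Suppose the segment $z+t(r,1)$, $0\leq t\leq T$, makes the crossings $E_1,E_2,\dots$ at times $t_1,t_2,\dots$, and put $\gamma_l=\gamma_{E_1}+\dots+\gamma_{E_{l-1}}$. Each unit interval contains $O(1)$ of the $t_l$, and
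\begin{equation}\label{eq:gamma}
Y(\gamma_l)=t_l+O(1),\qquad X(\gamma_l)=rY(\gamma_l)+O(1),\qquad\|\gamma_l\|_{j,s}\lesssim T .
\end{equation}
For $\chi\in V/V_\Z$, set $S_E(\chi)=\sum_{l\colon E_l=E}e(-\chi(\gamma_l))$. This also depends on $z$, $r$, and $T$.

\begin{lemma}\label{lem:formula}
There are functions $c_E(\omega)$, independent of $z,r,T$, with $|c_E(\omega)|^2+|c_E'(\omega)|^2\lesssim P_j(\lambda)$, such that
$$
\Big|\int_0^Tf(z+t(r,1))e(-\omega t)\,dt\Big|-\Big|\sum_Ec_E(\omega)S_E(\omega\,dY)\Big|
$$
has norm $O(P_j(\lambda)^{1/2}+T2^{-j})$ in $L^2(dz)$.
\end{lemma}

\begin{proof}
The chosen path defines a coordinate $Y$ on each triangle $\Delta$, and there $f$ is within $O(2^{-j})$ of a function $f_\Delta(Y)$. Let $\Psi_\Delta$ be the primitive in $Y$ of $f_\Delta(Y)e(-\omega Y)$ with mean zero on $\Delta$. Let $c_E$ be the value of $\Psi_\Delta-e(-\omega Y(\gamma_E))\Psi_{\Delta'}$ at the midpoint of the edge. Along the edge this expression varies by $O(2^{-j})$. Integrating triangle by triangle gives the formula, with an error $O(T2^{-j})$ plus the values of $\Psi$ at the two ends.

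By Lemma~\ref{lem:compare}, applied to pairs of points of $\Delta$, we have $\|\Psi_\Delta\|_2^2\lesssim P_j(\lambda)$. Applied to pairs in $\Delta\times\Delta'$ joined through the edge, it then gives $|c_E|^2\lesssim P_j(\lambda)$. Finally, $c_E$ is the Fourier transform of a measure with bounded support. So $c_E'$ is the convolution of $c_E$ with a Schwartz function, and~\eqref{eq:P} bounds it.
\end{proof}

\begin{lemma}\label{lem:block}
Suppose $j'>j$ is also thick, and put $T=2^{j'-j}$. There is $G\colon V/V_\Z\to[0,\infty)$ such that $P_{j'}(\lambda)\leq G(\lambda\,dy)P_j(\lambda)$ whenever $P_j(\lambda)\geq T^24^{-j}$, and such that for every $\chi$,
$$
\sum_{m=0}^{T-1}\ \sup\big\{G(\chi+\xi\,dX+\chi')\colon|\xi-m|\leq1,\ \|\chi'\|_{j,s}\leq1/T\big\}\lesssim1 .
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:formula} with $r=0$, we can take for $G$ a constant multiple of $T^{-2}(1+\sum_E|S_E|^2)$, averaged over $z$ and over the lengths in $[0,T]$. Fix $z$ and $E$. If $E_l=E_{l'}$ and $|X(\gamma_l-\gamma_{l'})|\leq1/T$, then $\gamma_l-\gamma_{l'}$ is represented by a loop of bounded length in $M_{j',s}$. There are $O(1)$ such classes. So the numbers $X(\gamma_l)$ are bounded, and each interval of length $1/T$ contains $O(1)$ of them. By the large sieve inequality,
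$$
\sum_{m=0}^{T-1}\Big|\sum_la_le(-mX(\gamma_l))\Big|^2\lesssim T^2\max|a_l|^2 .
$$
The perturbations allowed in the supremum change each phase by $O(1)$. Expanding in a power series in their coordinates gives the claim.
\end{proof}

\section{Resonant levels}\label{sec:res}

A set $B$ of pairs $(s,\lambda)$ is \emph{negligible} if $\int\sigma_s\{\lambda\colon(s,\lambda)\in B\}\,ds\leq2^{-cN}$ for some $c>0$ and all large $N$. Since $\int\lambda^2\,d\sigma_s\lesssim1$, it suffices to have such a bound uniformly on unit intervals of $\lambda$. The next proposition is in the spirit of the exclusion arguments in~\cite{AF,BS,ACF}. The difference is that frequencies are weighted by spectral mass.

\begin{proposition}\label{prop:res}
For each $\eps>0$ there is $\eta>0$ such that the pairs $(s,\lambda)$ with more than $\eps N$ $\eta$-resonant levels $j\leq N$ form a negligible set.
\end{proposition}

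We use the following device. Say that $B\subset\R$ has \emph{cost} $q$ on $[a,b]$ if for each $\Lambda\in\CD_a$, the sum of $P_b(\Lambda')$ over the $\Lambda'\in\CD_b$ which lie in $\Lambda$ and meet $B$ is at most $qP_a(\Lambda)$. By~\eqref{eq:P}, if sets $B_i$ have costs $q_i$ on nonoverlapping intervals, then $\bigcap B_i$ has mass $O(\prod Cq_i)$ in each unit interval. There are $2^{o(1)N}$ families of nonoverlapping subintervals of $[0,2N]$ of length at least $D$, where $o(1)\to0$ as $D\to\infty$. This proves:

\begin{lemma}\label{lem:cost}
Given $\beta,\eps>0$, let $D$ be large. Suppose that sets $B_{a,b}$, defined for some of the intervals $[a,b]\subset[0,2N]$ of length at least $D$, have cost $2^{-\beta(b-a)}$ on $[a,b]$. Then the $\lambda$ which lie in $B_{a,b}$ for a nonoverlapping family of total length at least $\eps N$ have exponentially small $\sigma_s$-mass.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:res}]
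Let $A$ be as in~\eqref{eq:dio}. Put $\delta=10^{-4}\vartheta/A$ and $\eps'=\delta\eps/100$, and take $K$ from Proposition~\ref{prop:typical} for $\eps'$.

\subsection*{Step 1} ({\em Stalled levels}):
Call a thick, $(p,S)$-expanding level $j$ \emph{stalled} if some $n\in V_\Z$ satisfies
$$
\|n-\lambda\,dy\|_{j,s}\leq1\quad\text{and}\quad\|\ell(n)\|_{I_{j+S}(s)}<2^{\vartheta S}\|\ell(n)\|_{I_j(s)} .
$$
Give a cell $I\times\Lambda$ of level $j$ the weight $\int_IP_j^s(\Lambda)\,ds$. For each cell there are $O_K(1)$ possible classes $n$. By Lemma~\ref{lem:compare} and~\eqref{eq:P}, the subcells of level $j+S$ containing a pair stalled at $j$ have total weight at most $C_Kp$ times that of the cell. These costs multiply as above. Consider the pairs with $m=\lceil\eps'N/S\rceil$ stalled levels in a given residue class modulo $S$. Over a unit interval of $\lambda$ their mass is $O\big(\binom{\lceil N/S\rceil+1}{m}(C_Kp)^m\big)$. Fix $p$ so small that this is exponentially small, and then fix $S$.

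Call a level \emph{exceptional} if it is stalled, or not thick, or not expanding. Outside a negligible set, there are at most $2\eps'N$ exceptional levels $j\leq N$.

\subsection*{Step 2} ({\em Captures}):
Fix $s$. Suppose that $a$ is thick, that $b=a+3D$, and that at least half of the levels in $[a+2D,b]$ are thick. Consider the classes $n=\lambda_n\,dy+\xi\,dX+\ell(n)\in V_\Z$, written at level $a$, such that
$$
\|\ell(n)\|_{a,s}\leq2^{-10D},\qquad|\xi|\leq2^D,\qquad\text{and either }|\xi|\geq2^{D-2}\text{ or }\ell(n)=0 .
$$
Let $B_{a,b}$ be the set of $\lambda$ within $2^{-b}$ of some such $\lambda_n$. We claim that for large $D$ it has cost $2^{-\beta(b-a)}$, with $\beta=\beta(K)>0$.

A given $\Lambda\in\CD_a$ involves $O(2^D)$ classes. Representing $\ell(n)$ by a form which is constant on each triangle, we get a wave $w_n$ with $|Dw_n-\lambda_n\,dy-\xi\,dX|_{a,s}\lesssim\|\ell(n)\|_{a,s}$. If $\ell(n)=0$, then $w_n\in\CE$ and $\langle f,w_n\rangle=0$. Otherwise Lemma~\ref{lem:wave} applies. In both cases $|\langle f,w_n\rangle|^2\lesssim4^{-D}P_a(\Lambda)$. Also $|Dw_n-\lambda_n\,dy|_{j,s}\lesssim2^{-D}$ for $j\in[a+2D,b]$.

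Fix $L=L(K)$ for which Lemma~\ref{lem:veech} holds. If some thick $j\in[a+2D,b]$ is $L$-flat for $\lambda_n$, then $P_b(\lambda_n)\leq4|\langle f,w_n\rangle|^2$. These classes contribute $O(2^{-D}P_a(\Lambda))$. For the other classes, \eqref{eq:decay} gives $P_b(\lambda_n)\lesssim2^{-\beta(L)D/2}P_j(\lambda_n)$, where $j$ is the first thick level in $[a+2D,b]$. By~\eqref{eq:split}, each element of $\CD_j$ contains $\lambda_n$ for only $O(1)$ of our classes. So these contribute $O(2^{-\beta(L)D/2}P_a(\Lambda))$, by~\eqref{eq:P}. This proves the claim.

\subsection*{Step 3} ({\em Most resonances begin with a capture}):
Suppose $(s,\lambda)$ has more than $\eps N$ resonant levels and at most $2\eps'N$ exceptional ones. By the maximal inequality, at least $\eps N/4$ of the resonant levels $j$ satisfy $j\geq\eps N/2$ and have at most $\delta(r+1)$ exceptional levels in $[j-r,j]$, for every $r$. Fix such a $j$, and fix $n$ with $\|n-\lambda\,dy\|_{j,s}\leq\eta$. Let $i\geq0$ be least such that this norm is at most $1$ at all levels in $[i,j]$. Put $l=j-i$ and $D_0=\lfloor\vartheta l/(100A)\rfloor$. Both are as large as we like when $\eta$ is small and $N$ is large.

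After each nonexceptional level in $[i,j]$, the norm of $\ell(n)$ grows by $2^{\vartheta S}$ in $S$ levels. Following the residue class with the fewest exceptional levels, we get
$$
\|\ell(n)\|_{i,s}\leq2^{-\vartheta l/2}\leq2^{-50AD_0}.
$$
Moreover $|\lambda-\lambda_n|\leq2^{-j}$. If $i\geq2D_0$, then the minimality of $i$ and~\eqref{eq:split} give $1/4\leq|\xi|\leq1$ at level $i$. In this case choose $D\in[D_0,2D_0]$ such that $a=i-D$ is thick. If $i<2D_0$, then $D_0\gtrsim\eps N$, and so outside a negligible set $|\lambda|\leq2^{D_0}$. At level $0$ we then have $\|n\|\lesssim4^{D_0}$ and $\|\ell(n)\|\leq2^{-48AD_0}$, so that $\ell(n)=0$ by~\eqref{eq:dio}. In this case take $a=0$ and $D=2D_0$.

In both cases $B_{a,a+3D}$ is defined and contains $\lambda$. The interval $[a,a+3D]$ lies in $[j-2l,j]$ and has length $\gtrsim l$. Select the intervals $[j-2l,j]$ greedily from the largest $j$ downward. This gives a nonoverlapping family of total length $\gtrsim\eps N$, and Lemma~\ref{lem:cost} finishes the proof.
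\end{proof}

Combining this with Proposition~\ref{prop:typical} and Lemma~\ref{lem:veech} (applied with $\eta/4$), we have:

\begin{corollary}\label{cor:flat}
Let $\eps>0$ and let $L$ be large. For $(s,\lambda)$ outside a negligible set, all but $\eps N$ levels $j\leq N$ have the following property: $j$ is not $L$-flat for any $(s',\lambda')$ with $s'\in I_j(s)$ and $|\lambda'-\lambda|\leq2^{-j-L}$.
\end{corollary}

\section{Large Fourier coefficients}\label{sec:fourier}

A measure which splits at most scales has few large Fourier coefficients. Results of this kind are due to Tsujii~\cite{Ts}, Rossi and Shmerkin~\cite{RS}, and Khalil~\cite{Kh}. We give a martingale proof of the version that we need. An interval $\Lambda$ is \emph{$\eta$-concentrated} for $\sigma$ if the normalized restriction of $\sigma$ to $\Lambda$ has variance at most $\eta^2|\Lambda|^2$.

\begin{lemma}\label{lem:flatten}
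For each $\eps>0$ there is $\eps_1>0$, and then for each $\eta>0$ there is $c>0$, such that the following holds for large $N$. Let $\sigma$ be a measure of mass at most $1$, and let $\|a\|_{L^2(\sigma)}\leq1$. Suppose that each $\lambda$ with $a(\lambda)\neq0$ lies in an $\eta$-concentrated element of $\CD_j$ for at most $\eps_1N$ levels $j<N$. Then every $1$-separated set of $t\in[-2^N,2^N]$ with $|\int e(\lambda t)a\,d\sigma|\geq2^{-cN}$ has at most $2^{\eps N}$ elements.
\end{lemma}

\begin{proof}
Let $\tau>0$ be small in terms of $\eta$, and let $c=\eps_1\tau/10$. Let $w_j(\lambda)$ be $1+\tau$ raised to the number of $i<\min(j,N)$ for which the element of $\CD_i$ containing $\lambda$ is concentrated. For $t$ in our set, put
$$
F_j^t=\E_\sigma(e(\lambda t)a\mid\CD_j),\qquad E_j^t=\int|F_j^t|^2w_j\,d\sigma .
$$
The $E_j^t$ increase with $j$ and lie between $4^{-cN}$ and $(1+\tau)^{\eps_1N}$. Call $j<N$ \emph{calm} for $t$ if $E_{j+i}^t\leq(1+\tau/2)^iE_j^t$ for all $i$. By the maximal inequality, at most $3\eps_1N$ levels are not calm. At a calm level, the concentrated elements of $\CD_j$ carry at most half of $E_j^t$. Moreover, in the norm of $L^2(w_j\sigma)$,
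\begin{equation}\label{eq:incr}
\|F_{j+i+1}^t-F_{j+i}^t\|^2\leq\tau2^iE_j^t .
\end{equation}

We claim that if $j$ is calm for both $t$ and $t'=t+d$, then $|d|\notin(2^{j-3},2^{j-2}]$. Suppose otherwise, with $E_j^{t'}\leq E_j^t$. Expand $F_{j+m}^{t'}=\E(e(\lambda d)F_\infty^t\mid\CD_{j+m})$ along the increments~\eqref{eq:incr}. For $i\geq m$ we gain a factor $O(2^{-i})$, because $e(\lambda d)$ varies by that much on elements of $\CD_{j+i}$. Using~\eqref{eq:incr} for $t'$ as well, we get
$$
\|F_j^{t'}-e(\lambda d)F_j^t\|^2\lesssim(2^m\tau+4^{-m})E_j^t .
$$
On the other hand, $e(\lambda d)$ has variance at least $\eta^2/4$ on each element of $\CD_j$ which is not concentrated. So the left side is at least $\eta^2E_j^t/8$. For large $m$ and small $\tau$ this is a contradiction.

A set whose mutual distances lie in $m$ dyadic ranges has at most $2^m$ elements. So at most $2^{3\eps_1N+4}$ of our $t$ have the same calm levels. For small $\eps_1$, there are at most $2^{\eps N/2}$ possible sets of calm levels.
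\end{proof}

\begin{proposition}\label{prop:sparse}
For each $\eps>0$ there is $c>0$ such that a typical $s$ has the following property. For every $h\in L^2(M)$ with $\|h\|_2\leq1$, the set of $t\in[-2^N,2^N]$ with $|\langle f\circ\phi_t^s,h\rangle|\geq2^{-cN}$ is covered by $O(2^{\eps N})$ unit intervals.
\end{proposition}

\begin{proof}
These correlations have the form $\int e(\lambda t)a\,d\sigma_s$ with $\|a\|\leq1$. We check the hypothesis of Lemma~\ref{lem:flatten} for a translate of the dyadic grid, outside a set of exponentially small mass. Such a set contributes an exponentially small error.

Call $j$ \emph{steep} if $P_{j+L}(\lambda)\leq(2/5)^LP_j(\lambda)$. This event has cost $O((4/5)^L)$ on $[j,j+L]$. By Lemma~\ref{lem:cost} and Corollary~\ref{cor:flat}, for large $L$ we may assume that fewer than $\eps_1N/5$ levels $j\leq N$ are steep or $L$-flat. Translate the grid at random, so that the binary digits of each $\lambda$ become independent. If $B$ is large, then for some translate we may also assume that, for all but $\eps_1N/2$ levels $j<N$, the point $\lambda$ is at least $2^{-j-B}$ from the ends of its interval $\Lambda\in\CD_j$.

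Suppose such a $\Lambda$ is $\eta$-concentrated, with mean at distance $2^{-j}d$ from $\lambda$. Write $P_{j+i}(\lambda)=A_i+R_i$, where $A_i$ is the integral over $\Lambda$. For $i\geq B+2$ we have $R_{i+1}\leq R_i/3$. For fixed $m$ and $i\leq m$ we have $A_i=(1+o(1))\sigma_s(\Lambda)/(1+4^id^2)$ as $\eta\to0$. Thus $A_i$ is nearly constant until $2^id$ is about $1$, and afterward it falls by a factor of at least $3$ per level. It follows that all but $B+O(L)$ of the levels in $[j,j+m]$ are steep or $L$-flat. Choose $m$ so that this is at least half of them, and then choose $\eta$. More than $\eps_1N$ concentrated levels would now give at least $\eps_1N/4-m$ steep or flat levels $j\leq N$, which is impossible.
\end{proof}

We also need to know that the frequencies $y(\gamma)$ are well separated. For this we adapt the nondivergence argument of Kleinbock and Margulis~\cite{KM}.

\begin{lemma}\label{lem:KM}
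Let $\CF$ be a family of primitive subgroups of $\Gamma$, closed under intersections and saturated sums. Attach Euclidean norms on $\Gamma\otimes\R$ to the windows inside $J$, changing by a bounded factor from one level to the next. Suppose that the covolume $\cov_I(W)$ of each $W\in\CF$ satisfies $\cov_J(W)\geq1$ and, with uniform constants, the conclusion of Lemma~\ref{lem:contract}. Then for $l\leq N$, outside a proportion $O(N^2\delta^{c})$ of $J$, all $W\in\CF$ have covolume at least $\delta$ at $l$ levels below $J$.
\end{lemma}

\begin{proof}
Put $m=2g+1$, $\delta_r=\delta^{r(m-r)/m^2}$, and $\zeta=\delta^{1/(2m^2)}$, with $\delta$ small. Consider the first level $j'$ at which some $W\in\CF$, of rank $r$, has covolume less than $\delta_r$. Let $j<j'$ be the last earlier level at which $\cov(W)\geq\delta_r/\zeta$. At level $j$ we have $\cov(W)\lesssim\delta_r/\zeta$. No other $W'\in\CF$ of rank $r$ satisfies this bound, because
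$$
\cov(W)\cov(W')\geq\cov(W\cap W')\cov(W+W')\geq\delta_r^2/\zeta^4 .
$$
So $W$ is determined by $r$ and the window of level $j$. It contracts by the factor $\zeta$ between $j$ and $j'$, which has probability $O(\zeta^\alpha)$. Sum over $r$, $j$, and $j'$.
\end{proof}

\begin{proposition}\label{prop:sep}
There is $\eta\in(0,1/10)$ such that a typical $s$ has the following property. If $N/2\leq j\leq N$, and $\gamma\in\Gamma$ satisfies $\|\gamma\|_{j,s}\leq2^{3\eta N}$ and $|y(\gamma)|\leq1$, then $\gamma=0$.
\end{proposition}

\begin{proof}
Put $m=\lfloor N/10\rfloor$ and $l=\lfloor m/(4A+4)\rfloor$. Define $|\gamma|_I^2=\|\gamma\|_I^2+4^m|\hol_I\gamma|^2$, where $\hol_I$ is the period in $M_I$. We first show that, for typical $s$, every $\gamma\neq0$ has $|\gamma|_{I_l(s)}\geq2^{cN}$. If $\hol\gamma\neq0$, then $|\gamma|\gtrsim2^{m/(A+1)}$ at level $0$ by~\eqref{eq:dio}, and this suffices.

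For the other classes, let $\CF$ consist of the primitive subgroups of $\ker\hol$ with $\kk$-invariant rational span. It contains $\ker\hol$ itself, since $dx$ and $dy$ are eigenvectors of $\kk$. A nonzero $W\in\CF$ spans a sum of subspaces $W_\iota\subset V_\iota^0$ of equal dimension. At least one of them is proper. This is clear if $\kk\neq\Q$. If $\kk=\Q$ and $W$ spans $V^0$, then $\TT$ is rational, so $M$ covers a torus and $V^0=0$. Thus $\cov_I(W)$ is a constant times a nonempty product of norms of admissible vectors, and Lemma~\ref{lem:drift} applies to it. Multiply the norm of each window $I$ of level $i$ by $2^{-\vartheta i/(8g)}C^{t}$, where $t$ counts the nonexpanding windows containing $I$ and $C=C(g)$ is large. By Lemma~\ref{lem:drift}, a constant multiple of these norms satisfies the hypotheses of Lemma~\ref{lem:KM}. (A contraction by $\delta$ takes $\gtrsim\log(1/\delta)$ levels.) With Proposition~\ref{prop:typical}, we conclude that for typical $s$ all nonzero $W\in\CF$ have covolume at least $2^{cN}$ at level $l$. A nonzero $\gamma\in\ker\hol$ generates such a $W$ of covolume $O(\|\gamma\|^{[\kk:\Q]})$. This proves the claim.

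The covolume of a subgroup in $|\cdot|_I$ is the Hodge norm of a fixed vector, so Lemma~\ref{lem:contract} applies to it. Use Lemma~\ref{lem:KM} for all primitive subgroups, together with Minkowski's theorem. We find that for typical $s$, every $\gamma\neq0$ has $|\gamma|_J\geq2^{c'N}$, where $J=I_{j-m}(s)$. For $I\subset J$ we now use the norms $(\|\gamma\|_I^2+4^m|\hol_J\gamma|^2)^{1/2}$. Their squared covolumes are sums of four squared Hodge norms of fixed vectors, so Lemma~\ref{lem:KM} applies again. Thus for typical $s$, every $\gamma\neq0$ has norm at least $2^{c''N}$ at $I=I_j(s)$. For $\gamma$ as in the statement, $|(x-sy)(\gamma)|\leq2^{3\eta N-j}$ and $|J|\leq2^{-j}$, so this norm is $O(2^{3\eta N})$. Take $3\eta<c''$.
\end{proof}

We can now show that the characters $\lambda\,dy$ spread out in the direction of $V^0$. The Hodge volume on $V^0$ is the symplectic volume, so it does not depend on the level.

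\begin{proposition}\label{prop:spread}
There is $c_0\in(0,1/10)$ such that, for every compact $K$, a typical $s$ has the following property. Let $i\in[0.9N,N]$ be $K$-thick. In the norm $\|\cdot\|_{i,s}$, let $\mathfrak D$ be the unit disc of $\TT$, and let $\mathfrak E\subset V^0$ be a centered ellipsoid containing the ball of radius $2^{-c_0N}$. Then for every $\chi\in V$,
$$
\int\#\{n\in V_\Z\colon\lambda\,dy-n\in\chi+\mathfrak D+\mathfrak E\}\,d\sigma_s(\lambda)\lesssim N\vol\mathfrak E .
$$
\end{proposition}

\begin{proof}
Majorize the indicator of $\mathfrak D+\mathfrak E$ by a function of integral $O(\vol\mathfrak E)$ with Fourier transform supported in the product of the polar sets. By Poisson summation, it suffices to show that
\begin{equation}\label{eq:sum}
\sum\big\{|\langle f\circ\phi^s_{y(\gamma)},f\rangle|\colon\gamma\in\Gamma,\ \|\gamma\|_{i,s}\leq2^{c_0N},\ |\hol_{i,s}\gamma|\leq1\big\}\lesssim N .
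\end{equation}

Let $d=\lfloor\eta N\rfloor$, with $\eta$ from Proposition~\ref{prop:sep}. Fix $p$ as in Lemma~\ref{lem:drift} for $C_0=4$. Fix $K_0$ and a large $S$ such that a typical $s$ has at most $\vartheta d/1000$ levels which are not both $K_0$-thick and expanding. Let $2^{-c_1N}$ bound the exceptional proportion in Lemma~\ref{lem:drift} for $l\geq d/2$. Apply Proposition~\ref{prop:sparse} with $\eps=c_1/4$, obtaining an exponent $c_2\leq c_1/4$. Put $\rho=2^{-c_2N/3}$ and $c_0=\min(c_2/(10g),\vartheta\eta/100)$.

A typical $s$ has a $K_0$-thick level $j\in[i-d,i-d/2]$. So fix $i$, $j$, and a $K_0$-thick window $J$ of level $j$ containing a point $s_0$ which satisfies Propositions~\ref{prop:sparse} and~\ref{prop:sep}. We use the coordinates of $M_{j,s_0}$, and consider $s\in J$ for which $i$ is $K$-thick.

\subsection*{Step 1} ({\em Matched points lie in few floors}):
For $\gamma$ as in~\eqref{eq:sum}, say that $z$ is \emph{matched} by $(s,\gamma)$ if $z$ and $z'=\phi^s_{y(\gamma)}z$ are at least $10\rho$ from $\Sigma$, and the average of $f(\phi_t^sz')\overline{f(\phi_t^sz)}$ over $0\leq t\leq\rho2^j$ has modulus at least $\rho$. The integral of this average over $z$ is the correlation in~\eqref{eq:sum}, and that sum has $O(1/\rho)$ terms. So the sum is at most
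\begin{equation}\label{eq:matched}
O(1)+\int\#\{\gamma\colon z\text{ is matched by }(s,\gamma)\}\,dz .
\end{equation}

Fix $z$. Cover the possible $z'$ by $O(\rho^{-2})$ squares of side $\rho$. On one of them, identified with $[0,\rho]^2$, define $h(X,Y)=\rho^{-1}f(z+(0,Y))$. If $z'=(X,Y)$ lies in this square, then $\langle f\circ\phi_{2^jY}^{s_0},h\rangle$ is $\rho$ times the above average, up to $O(2^{-j})$. By Proposition~\ref{prop:sparse}, the points $z'$ arising from all $(s,\gamma)$ lie in $O(2^{c_1N/2})$ \emph{floors}. Here a floor is an embedded rectangle of width $3\rho$ on which $y$ varies by at most $1$, and $z'$ lies in its middle third.

\subsection*{Step 2} ({\em Each floor gives one point of the cover}):
Let $\tilde M$ be the cover of $M$ with deck group $\Gamma$, on which $x$ and $y$ are functions. Fix a lift $\tilde z$. If $z$ is matched by $(s,\gamma)$, then $\gamma^{-1}\phi^s_{y(\gamma)}\tilde z$ has the same $y$ coordinate as $\tilde z$, and its $x$ coordinate differs by at most $2^{-i}$. Move it horizontally to the point $z^*$ with the same coordinates as $\tilde z$. Let $\CZ$ be the set of all points $z^*$ obtained in this way. The distance from $z^*$ to $\tilde z$ is $O(2^{c_0N})$ in the metric of $M_{i,s}$, and so it is $O(2^{c_0N+d})$ in that of $M_J$.

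Suppose two points of $\CZ$ lie over the same floor. The deck transformation $\delta$ relating the two lifted floors has $|y(\delta)|\leq1$ and $\|\delta\|_{j,s_0}\leq2^{3\eta N}$. By Proposition~\ref{prop:sep} it is trivial, and so the points coincide. Hence $\#\CZ\lesssim2^{c_1N/2}$. For given $s$, each $z^*$ arises from $O_K(1)$ classes $\gamma$, since $\gamma z^*$ is within distance $2$ of $\tilde z$ in $M_{i,s}$.

\subsection*{Step 3} ({\em Most of these points move away}):
For $z^*\in\CZ$, let $D_I$ be its distance from $\tilde z$ in the metric of $M_I$. Let $I$ be $K_0$-thick and expanding, with $D_I$ greater than a large constant $A_0$. Write $z^*=\delta z_1$ with $z_1$ at bounded distance from $\tilde z$, so that $\|\delta\|_I\gtrsim D_I$. For $K_0$-thick $I'$ lying $S$ levels below $I$, we have $\|\delta\|_{I'}\lesssim D_{I'}+2^S$. So if $\delta$ expands by $2^{\vartheta S}$, then $D_{I'}\geq2^{\vartheta S/2}D_I$. Therefore Lemma~\ref{lem:drift} applies.

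Thus, outside a proportion $2^{-c_1N}$ of $J$ depending on $z^*$, one of two things happens for typical $s$. Either $D_{I_i(s)}\geq2^{\vartheta d/10}$, in which case $z^*$ does not arise from this $s$. Or $D_I\leq A_0$ for some $K_0$-thick $I\ni s$ of level at most $i$. At a thick level only $O(1)$ points with the same coordinates as $\tilde z$ lie within $A_0$ of it. So for each $s$ the second case occurs for $O(N)$ points $z^*$. The exceptional pairs $(s,z^*)$ contribute $O(2^{-c_1N/2})$ to the mean of~\eqref{eq:matched} over $J$. Markov's inequality, summed over $i$ and $j$, gives~\eqref{eq:sum}.
\end{proof}

\section{Sheared averages}\label{sec:shear}

This section is independent of the others. It contains a discretized projection estimate of Marstrand type, for slopes in a Cantor set whose dimension may be too small for Falconer's exceptional set bound~\cite{Fal}. Orponen~\cite{Or} treats small sets of slopes under a regularity assumption on the projected set instead. The induction on scales is Dolgopyat's method, in the form used by Dyatlov and Jin~\cite{DJ}.

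Fix an integer $B$. A nonempty finite set $\CX\subset[0,1)$ \emph{splits at $b$} if every element of $\CD_{bB}$ which meets $\CX$ contains at least three elements of $\CD_{(b+1)B}$ which meet $\CX$.

\begin{proposition}\label{prop:shear}
Let $\beta\in(0,1)$ and let $B$ be large in terms of $\beta$. Let $\psi$ range over a bounded set of Schwartz functions with $\hat\psi$ supported in $\{1/4\leq|t|\leq2\}$. There is $c>0$ such that the following holds for large $R=2^k$. Let $\mu_r$, for $r$ in a unit interval, be measures on $[-1,1]$ with $\int\mu_r(\R)\,dr\leq1$, each giving mass at most $R^{-\beta}$ to every interval of length $1/R$. Suppose $\CX$ splits at all but $10^{-4}\beta^2k/B$ of the integers $0\leq b<k/B$. Then for some $\xi\in\CX$,
$$
\int\Big|\int(\mu_r*\psi_R)(\kappa+\xi r)\,dr\Big|\,d\kappa\leq R^{-c}.
$$
\end{proposition}

\begin{proof}
Construct a probability measure $\nu$ on $\CX$ as follows. When $\CX$ splits at $b$, divide the mass of each element of $\CD_{bB}$ equally between two nonadjacent children meeting $\CX$. Otherwise give it to one such child. Put
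$$
Q=B\lceil100/\beta\rceil,\qquad\tau=2^{-5B}/(2Q),\qquad p=1/(1-\tau),
$$
and let $H$ be a constant which is large in terms of these. Below, $o(1)$ refers to $H\to\infty$.

We may assume $r\in[0,1]$. Dilate $\kappa$ by $R$, and put $t=Rr$ and $\tilde\mu_t=R^{-1}\mu_r$. Define
$$
F_t=\tilde\mu_t*\psi,\qquad w_t=\tilde\mu_t*(1+|\cdot|/H)^{-4}.
$$
Then $|F_t|\lesssim w_t$ and $w_t(\kappa')\leq(1+|\kappa-\kappa'|/H)^4w_t(\kappa)$. For an interval $I\subset[0,R]$ with left endpoint $t_I$, set
$$
F_I(\xi,\kappa)=\int_IF_t(\kappa+\xi(t-t_I))\,dt,\qquad
w_I(\xi,\kappa)=\Big(\int_Iw_t(\kappa+\xi(t-t_I))^p\,dt\Big)^{1/p}.
$$
Let $C_l$ be the least constant such that
\begin{equation}\label{eq:induct}
\iint\frac{|F_I|^2}{w_I}\,d\kappa\,d\nu(\xi)\leq C_l\int_I\int\frac{|F_t|^2}{w_t}\,d\kappa\,dt
\end{equation}
for all $I$ of length $2^{lQ}$ and \emph{all} families $F_t$ with spectrum in $\{1/4\leq|\omega|\leq2\}$. By the inequalities of Cauchy--Schwarz and H\"older, $C_0\leq1$ and $C_{l+1}\leq2^{\tau Q}C_l$. We claim that
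\begin{equation}\label{eq:gain}
C_{l+1}\leq2^{7B\tau}C_l\quad\text{if $\CX$ splits at every $b$ with }lQ\leq bB<(l+2)Q .
\end{equation}

\subsection*{Step 1} ({\em A scalar inequality}):
Let $\Xi\in\CD_{lQ+6B}$ have positive measure, and let $\nu_\Xi$ be the normalized restriction of $\nu$. Let $1/8\leq|\omega|\leq4$. For $0\leq a<2^Q$, let $g_a>0$ and $z_a\in\mathbb C$. We show that
\begin{equation}\label{eq:scalar}
\int\Big|\sum_az_ae(\omega a2^{lQ}\xi)\Big|^2d\nu_\Xi(\xi)\leq2^{\tau(6B+5)}\|g\|_p\sum_a\frac{|z_a|^2}{g_a}.
\end{equation}
Let $\pi=g/\|g\|_1$. Let $q$ be the probability that two independent samples of $\pi$ satisfy $|a-a'|\geq2^{6B+3}$. For such a pair put $u=|\omega(a-a')|2^{lQ}$, and choose $b$ with $2^{-B}/4<u2^{-bB}\leq1/4$. Then $lQ+6B\leq bB<(l+2)Q$, so $\CX$ splits at $b$. On the two chosen children of an element of $\CD_{bB}$, the values of $u\xi$ differ by between $4^{-B-1}$ and $1/4$. Hence $|\hat\nu_\Xi(u)|\leq1-2^{-5B}$. Bound the Gram matrix of the functions $\pi_a^{1/2}e(\omega a2^{lQ}\xi)$ by its Hilbert--Schmidt norm, which is at most $(1-2^{-5B}q)^{1/2}\leq2^{-\tau qQ}$. So the left side of~\eqref{eq:scalar} is at most $2^{-\tau qQ}\|g\|_1\sum|z_a|^2/g_a$.

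Some interval of length $2^{6B+4}$ has $\pi$-mass at least $1-q$. So the entropy of $\pi$ is at most $6B+5+qQ$ bits. Jensen's inequality gives $\|\pi\|_p\geq2^{-\tau(6B+5+qQ)}$, and~\eqref{eq:scalar} follows.

\subsection*{Step 2} ({\em Proof of~\eqref{eq:gain}}):
Cut $I$, of length $2^{(l+1)Q}$, into consecutive intervals $I_a$ of length $2^{lQ}$. For $\xi\in\Xi$ let $\xi_0$ be the left endpoint of $\Xi$. Expand $F_{I_a}(\xi_0,\cdot)$ in a Taylor series about $\xi$. The $m$th term is $((\xi_0-\xi)2^{lQ})^m/m!$ times the function $F_{I_a}(\xi,\cdot)$ built from the family $((t-t_{I_a})2^{-lQ})^m\partial_\kappa^mF_t$. On our functions $\partial_\kappa$ is convolution with a Schwartz function, so it is bounded on $L^2(1/w_t)$. By~\eqref{eq:induct}, replacing $F_{I_a}(\xi,\cdot)$ with $F_{I_a}(\xi_0,\cdot)$ therefore costs $O(2^{-6B}C_l^{1/2})$ times the norm of the input. The same holds after summing over $a$, since $2^{\tau Q}\leq2$. Replacing $\xi$ with $\xi_0$ in the weights costs a factor $1+o(1)$.

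Let $G_a(\kappa)$ and $g_a(\kappa)$ be the values of $F_{I_a}$ and $w_{I_a}$ at $(\xi_0,\kappa+\xi_0a2^{lQ})$, and put $\zeta=(\xi-\xi_0)2^{lQ}$. It remains to see that
$$
\iint\frac{|\sum_aG_a(\kappa+\zeta a)|^2}{\|g(\kappa)\|_p}\,d\kappa\,d\nu_\Xi\leq(1+o(1))2^{\tau(6B+5)}\sum_a\int\frac{|G_a|^2}{g_a}\,d\kappa .
$$
For constant weights this is~\eqref{eq:scalar} and Plancherel's theorem. In general, take a real Schwartz function $\varphi$ with $\int\varphi^2=1$ and spectrum in $[-1/8,1/8]$. Apply the constant case to $H^{-1/4}\varphi((\kappa-\kappa_0)/\sqrt H)G_a(\kappa)$, with weights $g_a(\kappa_0)$, and integrate over $\kappa_0$. The weights vary on the scale $H$ and the shifts $\zeta a$ are at most $2^Q$, so the errors are $o(1)$. Altogether
$$
C_{l+1}\leq\big(1+O(2^{-6B})+o(1)\big)2^{\tau(6B+5)}C_l .
$$
Since $2^{-6B}/\tau\to0$ as $B\to\infty$, this gives~\eqref{eq:gain}.

\subsection*{Step 3} ({\em Conclusion}):
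The condition in~\eqref{eq:gain} fails for at most $2\cdot10^{-4}\beta^2k/B+2$ values of $l<k/Q$. So~\eqref{eq:induct} holds for $I=[0,R]$ with a constant $O(R^{\tau\beta/10})$. For our family, the integral on its right side is $O(1)$. Also $w_t\lesssim R^{-1-\beta}$, and $\int w_t\,dt$ has integral $O(1)$ and decays like $|\kappa|^{-4}$ outside $[-3R,3R]$. By H\"older's inequality, $\int w_I\,d\kappa\lesssim R^{-(1+\beta)\tau}R^\tau=R^{-\tau\beta}$ for each $\xi$. Cauchy--Schwarz now gives $\iint|F_I|\,d\kappa\,d\nu\lesssim R^{-2\tau\beta/5}$.
\end{proof}

\section{Proof of the main estimate}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
After rotating $M$, it suffices to treat the directions of the flows $\phi^s$ with $s\in[0,1)$. We choose the parameters in the following order.
\begin{enumerate}[(a)]
\item Put $k=\lfloor c_0N/(100g)\rfloor$, with $c_0$ from Proposition~\ref{prop:spread}.
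\item Use Corollary~\ref{cor:flat} and~\eqref{eq:decay} to find $\beta\in(0,1)$ such that, outside a negligible set, $P_N^s(\lambda)\leq4^{-\beta k}P_j^s(\lambda)$ for all $j\leq N-k/2$. Put $\eps=10^{-5}\beta^2$.
\item Choose $L$ such that, outside a negligible set, Corollary~\ref{cor:flat} has at most $\eps k/4$ exceptional levels. Put $\beta'=\min(1,\beta(L))/2$.
\item Choose $K$ such that a typical $s$ has at most $\eps\beta'k/10$ levels $j\leq N$ which are not $K$-thick.
\item Choose $B$ large, and then $\delta>0$ small. Put $\rho=2^{-\delta k}$.
\end{enumerate}
Call $(s,\lambda)$ \emph{good} if it avoids the negligible sets in (b) and (c).

For typical $s$, let $j$ be the first thick level with $j\geq N-k$, and let $J=I_j(s)$. The distinct windows $J$ so obtained are disjoint. Fix one, and fix $s_0\in J$ satisfying (d) and Proposition~\ref{prop:spread}. We use the coordinates of $M_{j,s_0}$. Put $r=4^j(s-s_0)$, which ranges over a unit interval, and $R=2^{N-j}$. Let $\sigma_r$ be $\sigma_s$ in the variable $\omega=2^j\lambda$.

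The measure $\sigma_\theta$ is the image of $\sigma_s$ under $\lambda\mapsto\lambda/\sqrt{1+s^2}$. The frequencies $|\lambda|>2^{N/10}$ are negligible, and $|J|\leq2^{-1.9N}$. So, at an exponentially small cost, we may freeze this factor, $b$, and $d\theta/ds$ on $J$. After a bounded dilation of $\psi$, it suffices to prove that
\begin{equation}\label{eq:goal}
\Big\|\int\sigma_r*\psi_R\,dr\Big\|_1\lesssim\rho^{1/8}
\end{equation}
on average over the windows $J$.

\subsection*{Step 1} ({\em Cutting the measures into pieces}):
Let $T=R^2$, and let $p_r$ be the convolution of $\sigma_r$ with the Fej\'er kernel of width $1/T$. Thus
$$
p_r(\omega)=\frac1T\int_M\Big|\int_0^Tf(z+t(r,1))e(-\omega t)\,dt\Big|^2dz .
$$
Replacing $\sigma_r$ with $p_r$ in~\eqref{eq:goal} costs $O(1/R)$. Take a Lipschitz $\varphi\geq0$ supported in $[-1,1]$ with $\sum_{m\in\Z}\varphi^2(\cdot-m)=1$. For $\omega\in\rho\Z$, put
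$$
\mu_r^\omega(\kappa)=\varphi^2(\kappa/\rho)p_r(\omega+\kappa),\qquad m(\omega)=\iint\mu_r^\omega\,d\kappa\,dr,\qquad P(\omega)=P_j^{s_0}(2^{-j}\omega).
$$
By Lemma~\ref{lem:compare}, $m(\omega)\lesssim P(\omega)$. Let $\check\mu_r^\omega\leq\mu_r^\omega$ be the part coming from good pairs whose frequency is within $2\rho$ of $\omega$. Call $\omega$ \emph{regular} if
$$
|\omega|\leq2^{j+N/10},\quad P(\omega)\geq2^{-3j/2},\quad m(\omega)\geq\rho^{3/2}P(\omega),\quad\iint\check\mu_r^\omega\geq(1-\rho)m(\omega).
$$
The sum of $P(\omega)$ over $|\omega|\leq2^{j+N/10}$ is $O(1/\rho)$. Hence, on average over $J$, the irregular $\omega$ have total mass $O(\rho^{1/2})$. For regular $\omega$, (b) and Lemma~\ref{lem:compare} show that $\check\mu_r^\omega/m(\omega)$ gives every interval of length $1/R$ mass at most
\begin{equation}\label{eq:frostman}
C\rho^{-3/2}4^{-\beta k}\leq R^{-\beta}.
\end{equation}

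Call a regular $\omega$ \emph{rough} if $\|\int\mu_r^\omega*\psi_R\,dr\|_1\geq\rho^{1/8}m(\omega)$. It is enough to show that the rough $\omega$ have total mass at most $\rho$. Suppose that they do not.

\subsection*{Step 2} ({\em Many pieces are shears of one another}):
Let $\mathfrak E\subset V^0$ be the ball of radius $R^{-4}$. Cover $V/V_\Z$ by $O(\rho^{-6}/\vol\mathfrak E)$ cells
$$
\chi+[0,\rho^3)\,dX+[0,\rho^3)\,dY+\mathfrak E .
$$
Sort the rough $\omega$ by a cell containing $\omega\,dY$, and by the value, up to $\rho$, of the bounded vector $(c_E(\omega)P(\omega)^{-1/2})_E$ from Lemma~\ref{lem:formula}. Some class $\Omega$ satisfies
\begin{equation}\label{eq:lower}
\sum_{\omega\in\Omega}P(\omega)\geq\rho^C\vol\mathfrak E ,
\end{equation}
with $C$ depending only on $M$. For $\omega\in\Omega$, let $\xi(\omega)\in[0,\rho^3)$ be its $dX$ coordinate in the cell.

Let $\omega,\omega'\in\Omega$. Modulo $V_\Z$ we have $\omega'dY=\omega\,dY+\xi\,dX+\kappa_0\,dY+\ell$, where $\xi=\xi(\omega')-\xi(\omega)$, $|\kappa_0|\leq\rho^3$, and $\|\ell\|\leq2R^{-4}$. By~\eqref{eq:gamma}, each term of $S_E((\omega'+\kappa)dY)$ equals the corresponding term of $S_E((\omega+\kappa+\kappa_0+\xi r)dY)$ times a factor $1+O(\rho)$ which does not depend on $\kappa$. The large sieve gives
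$$
\int_{-1}^1\Big|\sum_la_le(-\kappa Y(\gamma_l))\Big|^2d\kappa\lesssim T\max|a_l|^2 .
$$
So by Lemma~\ref{lem:formula}, for each $r$, the square roots of $\mu_r^{\omega'}(\kappa)/P(\omega')$ and $\mu_r^\omega(\kappa+\kappa_0+\xi r)/P(\omega)$ differ by $O(\rho)$ in $L^2(d\kappa)$. By regularity, both have norm at least $\rho^{3/4}$ in $L^2(d\kappa\,dr)$. Therefore
\begin{equation}\label{eq:shear}
\iint\Big|\frac{\mu_r^{\omega'}(\kappa)}{m(\omega')}-\frac{\mu_r^\omega(\kappa+\kappa_0+\xi r)}{m(\omega)}\Big|\,d\kappa\,dr\lesssim\rho^{1/4}.
\end{equation}

\subsection*{Step 3} ({\em The shears contain a Cantor set}):
Let $i$ be the first thick level with $i\geq j-k$, and let $q=\lfloor(j-i)/B\rfloor$. For $0\leq b<q$, the \emph{$b$th block} is the interval of levels $[j-(b+1)B,j-bB]$. Let $t_b$ be the number of its levels which are not thick, and let
$$
G_b(\omega)=P_{j-bB}^{s_0}(2^{-j}\omega)\big/P_{j-(b+1)B}^{s_0}(2^{-j}\omega)\leq1 .
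$$
The block \emph{decays} for $\omega$ if $G_b(\omega)\leq2^{-\beta'B}$. A regular $\omega$ lies within $2\rho$ of the frequency of a good pair. So by (c) and~\eqref{eq:decay}, all but $\eps k/B$ blocks decay.

We now shrink $\Omega$. First, keep only those $\omega$ with one fixed set of decaying blocks. Next, for $b=q-1,\dots,0$ in turn, divide the elements of $\CD_{bB}$ into two types, according to whether they have at least three children meeting $\xi(\Omega)$, and keep the heavier type. These choices reduce the sum in~\eqref{eq:lower} by a factor of at most $4^q$. For each $b$, the resulting set $\CX=\xi(\Omega)$ either splits at $b$ or has at most two children in every element of $\CD_{bB}$.

We bound the same sum from above. Let $\Xi\in\CD_{qB}$. At level $i$, the part of our cell with $dX$ coordinate in $\Xi$ lies in a translate of $2^{B+1}\mathfrak D+\mathfrak E$, and $\mathfrak E$ contains the ball of radius $2^{-5k}$. Distinct $\omega\in\Omega$ are brought into the cell by distinct elements of $V_\Z$. Cut the integral defining $P_i$ into intervals of length $2^{-i}$ and apply Proposition~\ref{prop:spread}. This gives
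$$
\sum_{\omega\in\Omega,\ \xi(\omega)\in\Xi}P_i^{s_0}(2^{-j}\omega)\lesssim4^BN\vol\mathfrak E .
$$
The terms $4^{-i}$ in $P_i$ contribute at most $2^{-N/2}\leq\vol\mathfrak E$ in total.

For $\Xi'\in\CD_{(b+1)B}$, let $G_b(\Xi')$ be the maximum of $G_b(\omega)$ over $\omega\in\Omega$ with $\xi(\omega)\in\Xi'$, or $0$ if there is none. The form $dX$ of level $j$ is $2^{(b+1)B}$ times that of level $j-(b+1)B$. Apply Lemma~\ref{lem:block} between the first and last thick levels of the $b$th block. It shows that the sum of $G_b(\Xi')$ over the children of any element of $\CD_{bB}$ is at most $C_K2^{t_b}$. (This is trivial if the block has fewer than two thick levels.) If the block decays and $\CX$ does not split at $b$, then the sum is at most $2\cdot2^{-\beta'B}$. Let $n$ be the number of blocks of this last kind. Since $P(\omega)\leq P_i^{s_0}(2^{-j}\omega)\prod_bG_b(\omega)$, we obtain
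$$
4^{-q}\rho^C\lesssim4^BN\,C_K^q\,2^{\sum t_b}\,2^{-\beta'Bn}.
$$
By (d) and (e), this forces $n\leq\eps k/B$. Adding the blocks which do not decay, and the integers $b\geq q$, we see that $\CX$ splits at all but $4\eps k/B$ of the integers $0\leq b<(N-j)/B$.

\subsection*{Step 4} ({\em The contradiction}):
Fix $\omega\in\Omega$. By~\eqref{eq:frostman} and Step 3, Proposition~\ref{prop:shear} applies to $\CX$ and the densities $\check\mu_r^\omega(\kappa-\xi(\omega)r)/m(\omega)$. It produces a slope $\xi(\omega')$ with $\omega'\in\Omega$. By~\eqref{eq:shear},
$$
\Big\|\int\mu_r^{\omega'}*\psi_R\,dr\Big\|_1\leq\big(R^{-c}+O(\rho^{1/4})\big)m(\omega').
$$
Here $c$ depends only on $\beta$ and $B$, which were chosen before $\delta$. So $\omega'$ is not rough, a contradiction. This proves~\eqref{eq:goal} and the theorem.
\end{proof}

\end{document}
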